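\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{const}[thm]{Construction}
\newcommand{\eps}{\varepsilon}
\newcommand{\wM}{\widetilde M}
\newcommand{\cU}{\mathcal U}
\newcommand{\ex}{\operatorname{ex}}

\title{Real Trees and Essential Laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An essential lamination of a closed $3$-manifold gives an action of its fundamental group on a real tree, by homeomorphisms and without a global fixed point. We prove the converse for all closed orientable irreducible $3$-manifolds. The tree need not carry an invariant metric, orientation or planar structure, and nothing is assumed about stabilizers. As a consequence, containing an essential lamination is inherited under maps of nonzero degree, and it follows from any minimal action on the circle that preserves a lamination.
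\end{abstract}

\maketitle

\section{Introduction}

By a construction going back to Stallings \cite{St}, a nontrivial action of a $3$-manifold group on a simplicial tree produces an incompressible surface. Morgan and Shalen \cite{MS} extended this to isometric actions on real trees, which produce measured laminations. The essential laminations of Gabai and Oertel \cite{GO} also have dual trees, but in general these have no invariant metric.

Trees of this purely topological kind are also the basis of the theory of \emph{zippers} of Calegari and Loukidou \cite{CL1}. A zipper is a disjoint pair of invariant real trees in the sphere at infinity of a hyperbolic $3$-manifold. Using Kim's fixed point dichotomy \cite{Kim}, Calegari and Loukidou \cite{CL2} showed that minimal zippers correspond to pseudo-Anosov flows without perfect fits. These arguments depend on having two trees, both embedded in the sphere.

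Our main result needs only one abstract tree.

\begin{thmA}[Laminations from trees]\label{main}
Let $M$ be a closed orientable irreducible $3$-manifold. If $\pi_1(M)$ acts on a real tree by homeomorphisms without a global fixed point, then $M$ contains an essential lamination.
\end{thmA}

It is known that the fundamental group of a closed $3$-manifold with an essential lamination has such an action; see \cite{GO,Fe}. Roberts, Shareshian and Stein \cite{RSS} studied actions on trees to find hyperbolic manifolds without Reebless foliations, and Fenley \cite{Fe} did so to find hyperbolic manifolds without essential laminations. Theorem~\ref{main} answers the following question affirmatively.

\begin{ques}
Is the fixed point property for real trees the only obstruction to the existence of an essential lamination?
\end{ques}

The closest earlier constructions start from an action on the line. Li \cite{Li} obtained a taut foliation from a left order when $M$ has Heegaard genus two. Zhao \cite{Zh} obtained from a left order a foliation of the complement of a ball; see also \cite{Ca}.

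\subsection{Laminar Manifolds}
Call $M$ \emph{laminar} if it contains an essential lamination. In this subsection all manifolds are closed, orientable and irreducible. By Theorem~\ref{main} and its known converse, $M$ is laminar if and only if $\pi_1(M)$ acts on a real tree without a global fixed point. In particular, the algorithm of Agol and Li \cite{AL}, which decides whether $M$ is laminar, decides whether such an action exists.

\begin{thmA}[Domination]
If there is a map $M\to N$ of nonzero degree and $N$ is laminar, then $M$ is laminar.
\end{thmA}

\begin{proof}
The group $\pi_1(M)$ surjects onto the fundamental group of a finite cover of $N$. This cover is laminar, so its group acts on a real tree without a global fixed point.
\end{proof}

Universal circles \cite{CD,CL1} typically come with invariant circle laminations. The next result goes in the other direction.

\begin{thmA}[Laminar circle actions]
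If $\pi_1(M)$ acts minimally on $S^1$ and preserves a nonempty circle lamination, then $M$ is laminar.
\end{thmA}

\begin{proof}
Take the orbit of one leaf and form its dual real tree. This consists of an open arc for each leaf, together with the ways of choosing a complementary interval of every leaf so that any two chosen intervals meet. No leaf is invariant, so a global fixed point would be an invariant choice. The intervals not chosen are pairwise nested or disjoint, and by minimality they cover $S^1$. This is impossible, since $S^1$ is compact and connected.
\end{proof}

\subsection{Sweeps and the Structure of the Proof}
An equivariant map from $\wM$ to the tree, in normal form with respect to a triangulation, is called a \emph{sweep}. Its levels are disjoint normal surfaces, as in Dunwoody's theory of tracks \cite{Du}, and we want them to be planes. Since there is no invariant measure, the levels have no total complexity to minimize.

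We look for an equilibrium instead. Give a surface the energy $-\chi+\eps w$, where $w$ is a weighted count of intersections with a graph. This is a variant of Scharlemann's generalized Thurston norm \cite{Sc}. A sweep is \emph{taut} if no level can lower its energy without crossing another level. Taut sweeps are easy to find when $\eps$ is large. We decrease $\eps$ and show that they continue to exist. As $\eps\to0$, their levels converge to an essential lamination (Section~\ref{lamination}).

At a critical value of $\eps$, some region between the levels becomes free to move along the tree. For generic weights there are essentially at most two such regions, and we push them until they are blocked (Section~\ref{tree}). The main difficulty is that a region may have a stabilizer which fixes no point just ahead of it. In order to move, it must then be swept out by new levels which are again taut. To find these levels, we solve a one-parameter family of boundary value problems on the region (Sections~\ref{paths} and~\ref{moving}). In such a family the difficulty does not recur, because a moving region can borrow its new levels from a later member of the family.

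The main topological tool is a gluing theorem (Section~\ref{gluing}). Its proof is modeled on Thurston's proof that compact leaves of taut foliations minimize the norm \cite{Th}. Following an equilibrium through generic critical values is an idea from parametric linear programming.

\section{Sweeps and Tests}

\subsection{Trees}
A \emph{real tree} is a Hausdorff space $Y$ in which any two distinct points are joined by a unique arc. Only the arcs will matter. A \emph{direction} at $y$ is a path component of $Y\setminus\{y\}$. Convergence in $Y$ always takes place in a finite subtree, which we metrize arbitrarily.

\subsection{Weighted complexes}
Fix $M$ as in Theorem~\ref{main} and write $G=\pi_1(M)$. A finite group acting on a real tree fixes a point, so $G$ is infinite. By geometrization, $\wM\cong\mathbb R^3$ and $G$ is torsion-free and residually finite; see \cite{AFW}. Fix a one-vertex triangulation of $M$; see \cite{JR2}.

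A \emph{complex} is a space $K$ made of tetrahedra glued along faces, with a subcomplex $\partial K$ and a free cocompact action of a subgroup $H\le G$ on the pair. We require that $K\setminus\partial K$ be equivariantly homeomorphic to an open subset of $\wM$ whose complement has no compact component. Two cases will occur:
\begin{itemize}
\item the \emph{closed case}, where $K=\wM$, $H=G$ and $\partial K=\varnothing$;
\item the \emph{pinned case}, where every component of $K$ meets $\partial K$.
\end{itemize}
Simplices and points of $\partial K$ are called \emph{pinned}. A \emph{closed} surface in $K$ is a compact surface without boundary in $K\setminus\partial K$. It bounds a compact region there, which is a ball if the surface is a sphere. All disks are taken in $K\setminus\partial K$.

Choose a center in each face and join it to the three corners by \emph{legs}. The vertices and centers are called \emph{markers}. The edges and legs form a graph $\beta$. Give each $H$-orbit of edges of $\beta$ a weight in $(1,2)$. We assume that these weights are linearly independent over $\mathbb Q$; in this section only Lemma~\ref{parity} uses this. The weight $w(F)$ of a surface is the weighted number of points of $F\cap\beta$, and its \emph{energy} is
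\[
E(F)=-\chi(F)+\eps\, w(F),\qquad \eps>0 .
\]
A disk or sphere is \emph{light} if its energy is at most $0$.

Normal surfaces are always drawn so that a normal arc meets just one leg, the one leading to the corner it cuts off, and meets it once. Thus a region which is bounded by normal surfaces and contains no marker is an $I$-bundle made of pieces between parallel normal disks.

\subsection{Sweeps}
Let $H$ act on a real tree $Y$.

\begin{defn}
A \emph{sweep} $f$ of $K$ over $Y$ assigns to each simplex $\sigma$, equivariantly, the following data:
\begin{itemize}
\item a finite tree $Y_\sigma$, spanned by marked points corresponding to the vertices of $\sigma$ (these points need not be distinct);
\item a continuous map $f\colon Y_\sigma\to Y$, injective on each edge of some finite subdivision.
\end{itemize}
For a face $\tau$ of $\sigma$, the tree $Y_\tau$ is the subtree spanned by the vertices of $\tau$, with the restricted map. If $\sigma$ is pinned, then $f$ is injective on $Y_\sigma$.
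\end{defn}

Let $\Delta$ be a tetrahedron and let $p\in Y_\Delta$. Each direction at $p$ splits the vertices of $\Delta$ into two sets, and so determines a normal disk. These disks cut out a region of $\Delta$, the \emph{block} of $p$, whose \emph{value} is $f(p)$. A vertex lies in the block of its marked point, and the center of a face lies in the block of the median of its corners. In this way every marker $m$ has a value $f(m)$.

A block is \emph{regular} if it contains no marker and $f$ is injective near $p$. Otherwise the block and the point $p$ are \emph{singular}. A regular block lies between two parallel normal disks.

The blocks of value $y$ glue together to form a submanifold $W_y$ of $K$, the \emph{slab} at $y$. Its frontier is a disjoint union of normal surfaces $S_d$, one for each direction $d$ at $y$. These are the \emph{levels} of $f$. Any finite set of slabs can be drawn disjointly, using the trees $Y_\Delta$. We write
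\[
W=W(f)=\bigsqcup_{y}W_y,\qquad S=\bigsqcup_d S_d .
\]
The quotient $W/H$ has finitely many singular blocks, and it contains each orbit of markers exactly once. Distances in $W$ and in $K$ are measured by chains of intersecting blocks and tetrahedra, respectively.

\subsection{Tests}

\begin{defn}
A \emph{test} for $f$ is an $H$-invariant closed neighborhood $U$ of $S$ in $W$, bounded by a surface $T$ in general position, such that:
\begin{enumerate}
\item $U$ is a normal collar of $S$ along $\partial K$ and in all but finitely many orbits of blocks;
\item no component of $U$ meets two different levels;
\item no component of $T$ is a light sphere.
\end{enumerate}
\end{defn}

Let $U_d$ be the union of the components of $U$ meeting $S_d$, and let $T_d=T\cap U_d$. We say that $U$ \emph{pushes} the markers in $U_d$ in the direction $d$. The \emph{vector} $\Delta(U)$ records the differences between $T/H$ and $S/H$ in Euler characteristic and in the number of points on each segment in which $W/H$ meets an edge of $\beta$. These differences are computed cell by cell and are finite by (1). They determine numbers $\Delta\chi(U)$, $\Delta w(U)$ and $\Delta E(U)$. A normal test is determined by its vector, up to normal isotopy.

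A test is \emph{optimal} if it minimizes $\Delta E$, and \emph{neutral} if $\Delta E=0$. The normal collar of $S$ is the \emph{trivial} test.

\begin{defn}
A sweep is \emph{taut} if no level has a closed component and $\Delta E(U)\ge0$ for every test $U$. Its \emph{excess} $\ex(f)\ge0$ is then the maximum of $\Delta\chi(U)$ over all neutral tests.
\end{defn}

Let $U$ be a normal test. Consider the subsegments of edges of $K$ in $W/H$ which meet $T$ exactly in their two endpoints, both on the same $T_d$. Call two of them adjacent if they are opposite sides of a band between parallel normal arcs. A connected class of such subsegments is a \emph{fold}, and its weight is the sum of the weights of the corresponding edges. A fold is \emph{anchored} if one of its subsegments borders the region containing the center of a face. A fold which is not anchored spans an $I$-bundle over a closed surface in $W/H$.

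A test is \emph{reduced} if it is normal, $T$ has no closed component, every component of $U$ meets $S$, and every fold is anchored and has weight at most $1/\eps$. Fix $L=L(\eps)$ larger than the diameter of any such fold, of any light normal sphere, and of any light disk in a normal surface.

\begin{lem}[Reduction]\label{reduce}
Suppose that no level has a closed component.
\begin{enumerate}
\item Every test can be changed into a reduced test without increasing $\Delta E$. If the test is optimal, this changes neither its vector nor the way it pushes markers.
\item There are finitely many reduced tests. Each is a collar in every regular block at distance more than $L$ from the markers it contains.
\item Two nested optimal reduced tests with the same markers are normally isotopic.
\end{enumerate}
\end{lem}

\begin{proof}
Spheres in $T$ bound balls in $W$. They are not light, so discarding them lowers the energy. Now apply Haken's normalization in $W/H$, with $S$ as a barrier; see \cite{JR2}. Each move is either an isotopy removing two points from an edge, or a surgery along a disk of weight zero, after which we discard the sphere if one appears. No move adds a point on $\beta$ or lowers $\chi$. Then slide each normal arc so that it meets only its own leg. Since the weights lie in $(1,2)$, this lowers $w$ unless the arc already met the legs in that way.

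Suppose that a fold has weight greater than $1/\eps$. A spanning tree of the fold has a neighborhood $D\times I$, where $D$ is a disk of that weight. Replace $D\times\partial I$ by $\partial D\times I$. This creates no sphere and changes the energy by $2-2\eps w(D)<0$.

An unanchored fold, a component of $U$ missing $S$, or an innermost closed component of $T$ is removed by deleting closed normal surfaces from $T/H$. These are not spheres, so the energy decreases. Each of these operations removes points from the edges, so by alternating them with normalization we reach a reduced test. If the test was optimal, no step changes $\chi$ or the intersection with $\beta$. This proves (1).

Each center borders at most three folds, so the number of subsegments in folds is bounded. If $U$ is not a collar in a regular block, then that block meets a fold inside $U$. This gives (2).

In (3), the region between the two tests is an $I$-bundle. A component with both sides on the same test would give an unanchored fold. Hence the region is a product.
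\end{proof}

From now on, optimal tests are taken to be reduced.

\begin{lem}[Light disks]\label{light}
Suppose that no level has a closed component, and let $U$ be optimal. Let $D\subset W$ be a light disk, disjoint from its translates, with $D\cap T=\partial D$. Then $\partial D$ bounds a disk $D'\subset T$, and $w(D')\le w(D)$.
\end{lem}

\begin{proof}
Suppose that $\partial D$ is essential in $T$. Compress $T$ along the translates of $D$ and push the result $T^*$ off $T$. No sphere appears, and the energy changes by $2E(D)\le0$. So $T^*$ is optimal, and normalizing it in the complement of $T$ does not change its intersection with $\beta$. The region between $T$ and $T^*$ contains no marker, and each of its components meets both surfaces. It is therefore a product, contradicting $\chi(T^*/H)-\chi(T/H)=2$.

So $\partial D$ bounds a disk $D'\subset T$. The sphere $D\cup D'$ bounds a ball $P$. Its interior misses $S\cup T$, since these surfaces have no closed components. The translates of $D'$ are disjoint, since nested translates would give a fixed point. Moving $T$ across the translates of $P$ gives a test, so $w(D')\le w(D)$.
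\end{proof}

For a taut sweep the trivial test is optimal. So Lemma~\ref{light} also applies to disks in a slab with boundary on a level.

\begin{lem}[Parity]\label{parity}
For each $\eps$ there is an invariant set $X$ of markers with the following property. Let $U\subset U'$ be tests with the same energy, and let $Z$ be the set of markers in $U'\setminus U$.
\begin{enumerate}
\item In the pinned case, $Z$ is empty or equal to $X$.
\item In the closed case, $Z$ is empty, $X$, the complement $X^c$, or the set of all markers.
\item If $\Delta\chi(U)=\Delta\chi(U')$, then $Z$ is empty or, in the closed case, the set of all markers.
\end{enumerate}
\end{lem}

\begin{proof}
Let $c$ be the difference of the Euler characteristics. For each orbit $e$ of edges of $\beta$, let $\omega_e$ be its weight and $n_e$ the difference of the numbers of points on it. Then $c=\eps\sum\omega_en_e$. By independence, an integer solution of this equation is determined by $c$. So the solutions form a cyclic group, and $(n_e)$ takes at most one nonzero value modulo $2$.

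On the other hand, $n_e$ is congruent modulo $2$ to the number of ends of $e$ in $Z$. This determines $Z$ up to complement in the closed case. It determines $Z$ in the pinned case, since $Z$ contains no pinned marker.
\end{proof}

\subsection{Finiteness and convergence}\label{finite}
Let $f$ be taut, so that the trivial test is reduced. A singular block without a marker meets a fold of the trivial test. Hence \emph{every singular block lies within distance $L$ of a marker in the same slab}, and the number of orbits of singular blocks is bounded in terms of $\eps$. This has three consequences.

First, only finitely many taut sweeps have given marker values.

Second, write $f_n\to f$ if, for every edge, the paths $f_n|Y_e$ converge uniformly to $f|Y_e$ after monotone reparametrization. These paths determine a sweep, since a metric tree is determined by the distances between points that span it. If the marker values of taut sweeps $f_n$ converge, then a subsequence of $f_n$ converges. Indeed, we may assume that the trees $Y_\sigma$ and their singular points do not depend on $n$, and that the singular values converge. The limit is obtained by collapsing those arcs between consecutive singular points whose images shrink to points.

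Third, as $\eps$ ranges over $[\eps_0,\infty)$, the pairs $(\Delta\chi,\Delta w)$ of reduced tests of taut sweeps range over a finite set. Here the sweep and the test may refer to different parameters in this range. Call $\eps$ \emph{critical} if $\Delta\chi=\eps\Delta w$ for one of the nonzero pairs. There are finitely many critical values in $[\eps_0,\infty)$. A test which is neutral at $\eps$ has energy $-\Delta\chi\cdot(1-\eps'/\eps)$ at $\eps'$. This proves the following.

\begin{lem}[Continuation]\label{cont}
A sweep which is taut at $\eps$ with excess $0$ remains taut as the parameter decreases to the next critical value, that value included.
\end{lem}

The \emph{core} of a sweep is the union of the blocks within distance $3L$ of a singular block. An isomorphism between components of cores is required to respect blocks, weights, stabilizers, and the partition of the frontier into levels.

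\begin{lem}[Locality]\label{local}
If each component of the core of $f$ is isomorphic to a component of the core of a taut sweep, then $f$ is taut. Neutral tests supported in corresponding components correspond.
\end{lem}

\begin{proof}
Suppose that a level has a closed component, and consider the compact region bounded by an innermost one. The values taken on this region form a finite subtree. At an extreme value we find a compact component of a slab whose whole frontier lies in one level. It has no regular blocks, so it is a component of the core. A taut sweep has no such component.

Hence Lemma~\ref{reduce} applies to $f$. A reduced test is a collar outside the $L$-neighborhood of the singular blocks, so it can be copied, one orbit of components at a time. A light sphere in the copy would lie in the core and could be copied back. So the copy is a test, and it has the same vector.
\end{proof}

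\section{Gluing}\label{gluing}

When taut sweeps converge, many slabs may merge into one. We show that the merged slab is again taut.

\begin{thm}[Gluing]\label{glue}
Let $f_n\to f$, where the $f_n$ are taut. Then $f$ is taut.

Moreover, let $U$ be a neutral test for $f$ with $\Delta\chi(U)\neq0$. For large $n$, there is a neutral test $U_n$ for $f_n$ with the same markers as $U$. It has the same vector as $U$, after summing over the segments that converge to a given segment. If $U$ pushes a marker in the direction containing a given point $z$, then so does $U_n$ for large $n$.
\end{thm}

\begin{proof}
We may pass to subsequences, so we assume that $f$ is obtained by collapsing as in Section~\ref{finite}. Every compact part of a level of $f$ is part of a level of $f_n$ for large $n$. So the levels of $f$ have no closed components. Every singular block of $f$ is a limit of singular blocks, and so is joined in $W=W(f)$ to a marker. It follows that a reduced test without markers is trivial.

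Let $U$ be an optimal test for $f$. Choose an invariant cocompact union $C$ of blocks of $W$ containing a large neighborhood of the markers. Then, outside $C$ and near its frontier, $U$ is a collar and no block is a limit of singular blocks. Enlarge $C$ so that no component of $W\setminus C$ is relatively compact in $K\setminus\partial K$.

For each point $p\in Y_\sigma(f)$ belonging to $C$, fix a small neighborhood. For large $n$ it corresponds to a subtree of $Y_\sigma(f_n)$, the \emph{window} of $p$. The levels of $f_n$ in a window can be drawn inside the corresponding block of $f$. We will cut $U$ along these levels.

\smallskip
\noindent\emph{Step 1: choosing a position.}
Components of $T\cap C$ which are normally parallel to $S$ in $W$ are drawn between the windows and $S$. A \emph{position} assigns to each remaining vertex of $T\cap C$, that is, each point on an edge of $K$, a point of the window of its segment. This is done equivariantly, weakly preserving the order along each segment. A vertex of $T_d$ on a pinned edge is held fixed, on the $d$-side of the nearby singular values of $f_n$, at a value that tends to the value of the slab.

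Each normal arc of these components then determines a path in the tree of its face. The \emph{variation} of the position is the sum, over representatives of the orbits of arcs, of the lengths of the images of these paths in $Y$. Choose a position of least variation.

The least variation tends to $0$ as $n\to\infty$. Therefore the values of the vertices in $W_y$ tend to $y$. Indeed, if a vertex had another limiting value, then in the limit its whole component would lie at that value, and the component would be parallel to $S$. So for large $n$ all the vertices lie well inside their windows.

\smallskip
\noindent\emph{Step 2: drawing.}
The position determines how $T$ interleaves with the levels of $f_n$ along the edges. Order the arcs along each leg as they are ordered along a chosen adjacent edge. Draw them straight between the edges and the legs. Then two arcs cross at most once.

In each tetrahedron choose a vertex. For each normal disk $\delta$ of $T$, let $\delta^*$ be the disk in the boundary of the tetrahedron which is bounded by $\partial\delta$ and misses this vertex. Draw $\delta$ as a slightly pushed-in copy of $\delta^*$. Remove circles of intersection inside the tetrahedron by innermost disk exchanges.

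This draws $T$ together with any locally finite family of levels. The pattern in which $T$ meets a given level depends only on their interleaving along the edges. In each tetrahedron this pattern changes at only finitely many values, which we call \emph{special}.

\smallskip
\noindent\emph{Step 3: light circles.}
We claim that one of the following holds:
\begin{itemize}
\item[(a)] $\Delta E(U)=\Delta\chi(U)=0$;
\item[(b)] no circle of intersection of $T$ with a level bounds a light disk in that level.
\end{itemize}

Suppose that (b) fails. Among all such disks in all levels, let $D$ have least weight, and choose it innermost in its level. Since $D$ has bounded diameter, it lies in $W$ for large $n$. By the choice of $C$, it lies in $C$. It is disjoint from its translates. By Lemma~\ref{light}, $\partial D$ bounds a disk $D'\subset T$ with $w(D')\le w(D)$, and $D'$ also lies in $C$.

Draw all the slabs of $f_n$ whose values are special in a tetrahedron meeting $D'$. Between these slabs, the pieces of $T$ are products. So an innermost subdisk of $D'$ lies in one slab. It is a component of the intersection of $T$ with that slab, and so is disjoint from its translates. By Lemma~\ref{light} for $f_n$, its boundary bounds a disk of weight at most $w(D')$ in a level. The choice of $D$ gives $w(D)=w(D')$.

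Replace the translates of $D'$ by those of $D$. The resulting test $U^*$ is optimal, is nested with $U$, and has the same $\Delta\chi$. By Lemma~\ref{parity}, the region between them contains all the markers or none. In the first case one of the two tests has no markers and is trivial, so (a) holds.

In the second case $U^*$ is normally isotopic to $U$, by Lemma~\ref{reduce}. It therefore defines a new position of $T$, with the same pinned vertices. Its arcs are made of subarcs of the old arcs and of subarcs of levels. The subarcs in $D'$ have been discarded, and at least one of them crosses an interval of levels next to the level of $D$. So the variation has decreased, which is a contradiction. This proves the claim.

\smallskip
\noindent\emph{Step 4: the induced test.}
In case (a), $f$ is taut, and $U$ is not a test to which the second assertion applies. So assume (b).

Let $u$ be a value in a window at $y$, and let $d$ be a direction at $y$. One direction at $u$ \emph{faces} $d$, namely the one containing a fixed point of $d$ outside the window. Define $U_n$ in the slab $W_u(f_n)$ as follows. Start with a thin collar. For each $d$, add $U_d\cap W_u(f_n)$, trimmed back from the collars of all levels except the one facing $d$. In a block where $u$ is not special, and near the frontier of $C$ and $\partial K$, the result is normally isotopic to a collar. Extend it by collars.

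The frontier of $U_n$ is made of pieces of $T$ and of levels, glued along curves. A light sphere in it would have a piece which is a light disk, since the other planar pieces have nonnegative energy. By (b), this piece does not lie in a level. By (b) and Lemma~\ref{light} for $f_n$, it does not lie in $T$. Hence $U_n$ is a test.

We compute its vector one open cell of $C$ at a time, using the compactly supported Euler characteristic. Fix a cell and a direction $d$. For a value $z$ in the window which is not special, let $A_z$ be the side of the level at $z$ facing away from $d$, and put
\[
\psi(z)=E\bigl(\partial(A_z\setminus U_d)\bigr)-E(\partial A_z).
\]
This is a step function on a small star about $y$, which we take to include an arc in $d$. Cut and paste preserves energy. So the contribution of $U_d\cap W_u(f_n)$ to $\Delta E(U_n)$ is the value of $\psi$ next to $u$ on the side facing $d$, minus the sum of its values next to $u$ on the other sides.

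The sum over $u$ telescopes. At the tip of the star in $d$ we have $\psi=E(T_d)-E(S_d)$, and at the other tips $\psi=0$. Summing over $d$ and over the orbits of cells gives $\Delta E(U_n)=\Delta E(U)$. The same computation applies to each coordinate of the vector.

Thus $\Delta E(U)\ge0$, and $f$ is taut. The remaining assertions follow from the construction of $U_n$.
\end{proof}

\begin{const}[Opening a neutral test]\label{open}
Let $U$ be a neutral test for a taut sweep $f$. For each direction $d$ such that $U_d$ is not a collar, insert an arc into $Y$ between $d$ and its base point. Let the stabilizer of $d$ act trivially on this arc. Give the region $U_d$ a value in the interior of the arc. This defines a sweep $f^U$ over the enlarged tree.

The sweep $f^U$ is taut. Indeed, a test in $W\setminus U$ or in $U_d$, attached to either side, gives a test for $f$ with the same $\Delta E$. Moreover $f^U\to f$ as the chosen values approach the base points.
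\end{const}

Applying Theorem~\ref{glue} to this limit gives the following.

\begin{cor}[Exchange]\label{exch}
Let $U,U'$ be neutral tests for a taut sweep, with $\Delta\chi(U')\ne0$. Then there are neutral tests $U_1\subset U_2\subset U\subset U_3$ with
\[
\Delta(U')=\Delta(U_1)+\Delta(U_2)+\Delta(U_3)-2\Delta(U).
\]
The markers of $U_1$ are those pushed in the same direction by $U$ and $U'$. The markers of $U\setminus U_2$ are those pushed in different directions. The markers of $U_3\setminus U$ are those of $U'$ outside $U$, and $U_3$ pushes them as $U'$ does.

In particular, if $U$ and $U'$ push the same markers in the same directions, then they are normally isotopic. If they push the same markers, each in two different directions, then $\Delta\chi(U')=-\Delta\chi(U)$.
\end{cor}

\section{Paths of Sweeps}\label{paths}

In this section, $K$ is a pinned complex with at most one orbit of unpinned vertices, and $H$ acts on $Y=[0,1]$ by increasing homeomorphisms. Values are called \emph{heights}. By Section~\ref{finite} and Theorem~\ref{glue}, the taut sweeps form a compact metrizable space.

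Fix a continuous nondecreasing family $\Gamma$ of equivariant height functions on the pinned vertices, running from the constant $0$ to the constant $1$. Fix representatives of the orbits of markers. A \emph{path} is a continuous family $s\mapsto f_s$ of taut sweeps such that:
\begin{itemize}
\item the height of every marker is nondecreasing in $s$;
\item the heights of the pinned vertices belong to $\Gamma$;
\item the heights of the representatives add up to $s$.
\end{itemize}

Paths are equicontinuous. Otherwise a sequence of shorter and shorter subpaths would converge to a nondegenerate continuum of taut sweeps with the same marker heights, and there are only finitely many such sweeps.

\begin{thm}[Existence of paths]\label{path}
For every $\eps>0$ there is a path from the constant sweep $0$ to the constant sweep $1$.
\end{thm}

\subsection{Splicing}
Fix $\eps$, and let $X$ be as in Lemma~\ref{parity}. A nontrivial neutral test has marker set $X$. It is nontrivial in only one orbit of directions, since its part in each orbit is again a neutral test. So it is either \emph{upward} or \emph{downward}, and the heights of the markers in $X$ lie in one $H$-orbit.

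Let $\cU$ be the set of taut sweeps having an upward neutral test with $\Delta\chi>0$. Define $\cU'$ in the same way using downward tests. These sets are open by Theorem~\ref{glue}. By Corollary~\ref{exch}, they are disjoint and the test is unique.

For a taut sweep $f$, let $\Theta(f)$ be the set of pairs of markers $(m,m')$ at distance at most $20L$ such that $m\in X$, $m'\notin X$ and $f(m)=f(m')$. It is a finite union of orbits. An assignment of heights is \emph{separated} relative to $f$ if $m$ is at least as high as $m'$ for all $(m,m')\in\Theta(f)$.

\begin{lem}[Splicing]\label{splice}
Let $f$ be taut, with the markers of $X$ below height $1$. Let $f',f''\in\cU$ be sufficiently close to $f$ and separated relative to $f$. Then $f\in\cU$.

Suppose also that the heights of $f'$ on $X$, together with the heights of $f''$ on the other markers, are separated. Then these are the marker heights of a sweep $f'*f''\in\cU$. It depends continuously on $(f',f'')$, and $f'*f'=f'$.
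\end{lem}

\begin{proof}
Open the upward test $U'$ of $f'$. Call a singular point of the opened sweep \emph{red} if its block lies in $U'$, and \emph{blue} otherwise. A red point has the height of a nearby marker in $X$. A blue point has the height of a nearby marker outside $X$.

Fix a height $t$ and a region of $K$ of diameter $10L$. By separation, the red points in this region with heights near $t$ lie above the blue ones. The levels in between are parallel in the region. As the region varies, they fit together to form a normal surface in $W_t(f)$, which we call the \emph{cut} of $f'$.

The cut is locally a level, so it has no light sphere. It bounds an upward test for $f$ with marker set $X$. By telescoping, this test has the same $\Delta E$ and $\Delta\chi$ as $U'$. Hence $f\in\cU$, and by uniqueness $f'$ and $f''$ have the same cut.

Now, near each height $t$, use the opened $f'$ above the cut and the opened $f''$ below it. The heights fit together because the mixed heights are separated. When a red and a blue height coincide, keep the red points in an inserted arc as in Construction~\ref{open}. Each component of the resulting core comes from one of the two opened sweeps, so the result is taut by Lemma~\ref{local}. Closing the inserted arcs gives $f'*f''$, which is taut by Theorem~\ref{glue}. Its red part is an upward neutral test with $\Delta\chi>0$.

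For continuity, suppose that $f'_n\to f'$, and pass to a subsequence on which the opened trees are constant. The red parts then converge to an upward neutral test for $f'$ with marker set $X$, which must be $U'$. The same holds for $f''$, so the splices converge.
\end{proof}

\subsection{Sorting}
Along a path, let $x(s)$ be the sum of the heights of the representatives in $X$. The path is \emph{sorted} on an interval if first only the markers of $X$ move, and afterwards only the other markers move. Either stage may be empty. A path which is locally sorted is sorted. Among paths with given endpoints, a sorted path has the largest possible value of $x(s)$ for every $s$.

\begin{lem}[Sorting]\label{sort}
Suppose that a path maximizes $\int x(s)\,ds$ among the paths with its endpoints, or among those that also avoid $\cU'$. Then it is sorted on every interval $J$ on which it lies in $\cU$.
\end{lem}

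\begin{proof}
First suppose that on some interval $[a,c]\subset J$ the path is close to a sweep $f$ and separated relative to $f$. By monotonicity, $f_s*f_{s'}$ is defined whenever $a\le s'\le s\le c$. Follow $f_s*f_a$ for $s\in[a,c]$, and then $f_c*f_{s'}$ for $s'\in[a,c]$. After reparametrization, this is a sorted path in $\cU$ from $f_a$ to $f_c$. By maximality, the original path is sorted on $[a,c]$.

We may assume that $J$ is open. Let $N\subset J$ be the closed set of parameters near which the path is not sorted, and suppose that $N\neq\varnothing$. Choose $s_0\in N$ for which $\Theta(f_{s_0})$ has the fewest orbits. Then $\Theta(f_s)=\Theta(f_{s_0})$ for all $s\in N$ near $s_0$.

Suppose that $s_0$ is isolated in $N$. Then $X$ is stationary just before $s_0$, and the other markers are stationary just after it. So near $s_0$ the path is separated relative to $f_{s_0}$. By the first paragraph it is sorted there, a contradiction.

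Otherwise, choose $a<b<c$ in $N$ close to $s_0$, and let $(m,m')\in\Theta(f_{s_0})$. At points of $N\cap[a,c]$ the markers $m$ and $m'$ have equal heights. On each complementary interval the path is sorted, so $m$ moves first and stays at least as high as $m'$. Thus the path is separated on $[a,c]$, and hence sorted there. This contradicts $b\in N$.
\end{proof}

\subsection{Construction of paths}
The number of normal arcs at a corner is a linear function of the numbers of points on the three edges of the face. So the weight of a normal surface is $\sum\widetilde\omega_en_e$, summed over the edges of $K$. The \emph{effective weights} $\widetilde\omega_e$ are positive and independent over $\mathbb Q$.

\begin{proof}[Proof of Theorem~\ref{path}]
First let $\eps$ be large. For each member of $\Gamma$, place every unpinned vertex at the median, with respect to the effective weights, of the heights of its pinned neighbors. This median is unique, continuous and nondecreasing. Map every tree $Y_\sigma$ injectively.

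No level has a closed component, since each unpinned vertex has a pinned neighbor at least as high and one at least as low. For $\eps>1$ a reduced test has no folds. So a nontrivial one is obtained by pushing the unpinned vertices up or down. Edges between unpinned vertices contribute nothing to $\Delta w$, and by the choice of the median $\Delta w>0$. Hence these sweeps are taut for large $\eps$, and they form a path.

By Lemma~\ref{cont}, it remains to replace a path at a given $\eps$ by one that avoids $\cU\cup\cU'$. The constant sweeps lie in neither set. By equicontinuity there is a path maximizing $\int x$.

Suppose that it meets $\cU$, and let $(a,c)$ be a maximal interval on which it lies in $\cU$. It is sorted there by Lemma~\ref{sort}. So either only $X$ moves just after $a$, or $X$ is stationary just before $c$. In the first case the sweeps just after $a$ are separated relative to $f_a$, and Lemma~\ref{splice} gives $f_a\in\cU$. In the second case it gives $f_c\in\cU$. Both are contradictions.

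So there is a path avoiding $\cU$. Reversing $[0,1]$ and the parameter shows in the same way that there is a path avoiding $\cU'$. The paths avoiding $\cU'$ form a compact set. Maximizing $\int x$ among them gives, by the same argument, a path avoiding both sets.
\end{proof}

\section{Moving a Neutral Test}\label{moving}

We return to the closed case, with $G$ acting on an arbitrary real tree $Y$. A nontrivial neutral test is \emph{minimal} if it contains no other nontrivial neutral test.

\begin{thm}[Moving]\label{move}
Let $f$ be a taut sweep of $\wM$, and let $U$ be a minimal neutral test with $\Delta\chi(U)\ne0$. Then there are taut sweeps $f_n\to f$ with the following properties.
\begin{enumerate}
\item Each marker of $U$ moves into the direction in which it is pushed, and the other markers do not move.
\item The core of $f_n$ consists of the core of $W\setminus U$ and the cores of slabs with two sides which contain the markers of $U$.
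\end{enumerate}
\end{thm}

\begin{proof}
By minimality, $U$ is nontrivial in a single orbit of directions. Let $d$ be one of these, based at $y$, and let $H$ be its stabilizer. Put $V=U_d$, the region between $S_d$ and $T_d$.

\smallskip
\noindent\emph{Step 1: a pinned complex.}
Consider the blocks of $V$ within distance $10L$ of its singular blocks. For each of them, take a separate copy of the tetrahedron containing it. Glue two copies along a face whenever their blocks are adjacent across that face. Call the result $K$.

Each normal disk bounding a block cuts off a vertex, an edge or a face of its tetrahedron. Let $K^+$ and $K^-$ be the unions of the simplices cut off by $S_d$ and by $T_d$, respectively. Let $\partial K$ be the union of $K^\pm$ and the unglued faces. Then $K\setminus\partial K$ is the interior of the chosen part of $V$, with open collars added along $S_d$ and $T_d$. Every point of $\wM$ outside this part can be joined to $S_d\cup T_d$ without entering it, and these surfaces have no closed components. So $K$ is a pinned complex. It has at most one orbit of unpinned vertices.

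Call a normal surface in $K$ \emph{spanning} if it is $H$-invariant, has no closed component, and agrees with $S_d$ on $\partial K$ and separates $K^+$ from $K^-$. It misses $K^\pm$, so after a normal isotopy it lies in $V$. By Lemma~\ref{reduce} and the minimality of $U$, the spanning surfaces of least energy are exactly $S_d$ and $T_d$.

The weights that $K$ inherits from $M$ need not be independent. Since $\Delta\chi(U)\neq0$, the equation $E(S_d)=E(T_d)$ defines an affine hyperplane of weights which misses the origin. So we may perturb the weights within this hyperplane to make them independent. Only finitely many vectors of reduced tests occur. Hence, for a small perturbation, $S_d$ and $T_d$ remain the only spanning surfaces of least energy, and every sweep which is taut for the new weights is taut for the old ones. We use the new weights in Step~3.

\smallskip
\noindent\emph{Step 2: an action on the interval.}
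Choose points $y_n\to y$ on an arc in $d$. For $g,h\in H$ and large $n$, the points $gy_n$ and $hy_n$ lie on a common arc starting at $y$. Pass to a subsequence so that their order on this arc is eventually constant, for all $g$ and $h$. This gives a left-invariant total preorder on $H$.

If all elements are equivalent, let $H$ act trivially on $[0,1]$. Otherwise there is no least class. In this case, line up intervals indexed by the classes, with total length $1$, and let $H$ permute them affinely. In either case $H$ acts on $[0,1]$, and there are points arbitrarily close to $0$ whose orbit contains a point $t$ such that the order of the points $ht$ is the given preorder. Call such points \emph{good}.

\smallskip
\noindent\emph{Step 3: a taut sweep of $V$.}
We claim that there is a taut sweep of $K$ with the following properties:
\begin{itemize}
\item $K^+$ has height $1$ and $K^-$ has height $0$;
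\item the levels next to $1$ and to $0$ are $S_d$ and $T_d$, respectively;
\item all singular heights in $(0,1)$ lie in the orbit of a good point.
\end{itemize}
Good points also accumulate at $1$, so the claim is symmetric in $S_d$ and $T_d$. We may therefore assume that $\Delta\chi(U)>0$.

Choose representatives $v$ of the orbits of vertices of $K^\pm$, and give $hv$ the height $hx^\pm$. Let $\Gamma$ be the family obtained as $(x^+,x^-)$ moves from $(0,0)$ to $(1,0)$ and then to $(1,1)$. Choose $\eps'>\eps$ so close to $\eps$ that $(\eps,\eps']$ contains no critical value and $S_d$ is the only spanning surface of least energy at $\eps'$. Theorem~\ref{path} gives a path $g_s$ at $\eps'$, and it is also a path at $\eps$.

Let $s_0$ be a parameter at which $(x^+,x^-)=(1,0)$. A slab of $g_{s_0}$ with height in $(0,1)$ has no pinned marker. So the whole slab is both an upward and a downward test, with opposite energies, and these tests are neutral. As $\eps'$ is not critical, they are trivial.

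Hence all the levels of $g_{s_0}$ are copies of one spanning surface $F$. Since $S_d$ bounds a downward test in the slab at height $1$, we have $E(F)\le E(S_d)$ at $\eps'$. Thus $F=S_d$, and $V$ lies at height $0$. In particular $s_0$ is unique.

For $s>s_0$, every pinned marker has positive height. Then so does every marker. Otherwise the whole slab at height $0$ would be a test with empty frontier and negative $\Delta E$.

Now work at $\eps$. Here $V$ is an upward neutral test for $g_{s_0}$. So $g_{s_0}\in\cU$, and $X$ is the set of markers of $V$. By equicontinuity, if $s_1>s_0$ is close to $s_0$, then every path from $g_{s_0}$ to $g_{s_1}$ stays in $\cU$. By Lemma~\ref{sort}, one of these paths is sorted. Since $x(s_1)>0$, it begins with a stage in which only $X$ rises.

Stop early in this stage, when a marker of $X$ has a good height. All singular heights in $(0,1)$ lie in the orbit of this height. The level next to $1$ is still $S_d$. The level next to $0$ has the same energy as $S_d$, by telescoping, and has $X$ on its other side. So it is $T_d$. This proves the claim.

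\smallskip
\noindent\emph{Step 4: insertion.}
Write the singular heights in $(0,1)$ as $ht$, and replace $ht$ by $hy_n$. Up to the action of $H$, only finitely many equalities and inequalities between nearby heights are involved. For large $n$ they are all preserved.

Cut the slab $W_y$ along $T$, and leave $W_y\setminus U$ at the value $y$. Sweep the chosen blocks of $V$ by the relabeled sweep, from $T_d$ at $y$ to $S_d$ further out in $d$. Sweep the remaining blocks of $V$, which are regular, monotonically. Extend this $G$-equivariantly. The resulting sweeps $f_n$ converge to $f$ and satisfy (1) and (2). They are taut by Lemma~\ref{local}, applied with the opened sweep $f^U$ and the sweep of Step~3.
\end{proof}

\section{Taut Sweeps over a Tree}\label{tree}

Let $G$ act on a real tree without a global fixed point. Pass to the convex hull of an orbit, which is a countable union of arcs, and add an endpoint to every ray that has none. Call the result $Y$. Every global fixed point in $Y$ is one of the added ends. A sweep of $\wM$ over $Y$ is \emph{nontrivial} if its markers do not all have the same value.

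\begin{thm}[Existence of taut sweeps]\label{exist}
For every $\eps>0$ there is a nontrivial taut sweep of $\wM$ over $Y$.
\end{thm}

\subsection{Large parameters}

\begin{lem}[The first sweep]\label{start}
Theorem~\ref{exist} holds for all large $\eps$.
\end{lem}

\begin{proof}
Fix a vertex $v$, and represent each edge $e$ of $M$ by an edge from $v$ to $g_ev$. For a direction $d$, put
\[
\delta_e(d)=
\begin{cases}
2&\text{if } d\cap g_ed=\varnothing,\\
-2&\text{if } d\cup g_ed=Y,\\
0&\text{if $d$ and $g_ed$ are nested.}
\end{cases}
\]
Call $d$ \emph{bad} if $\sum\widetilde\omega_e\delta_e(d)<0$. We first find a point $x$ which is not a global fixed point and has no bad direction.

Suppose that $G$ fixes an end $\xi$. Take $x$ far out on a ray to $\xi$, so that all the points $g_e^{\pm1}x$ lie on this ray. The direction toward $\xi$ has $\delta_e=0$ for all $e$, and the other directions have $\delta_e\ge0$.

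Suppose that $G$ fixes no end. If $d\cap d'=\varnothing$, then $\delta_e(d)+\delta_e(d')\ge0$. So any two bad directions meet. Since every ray in $Y$ has an endpoint, the bad directions, each taken with its base point, have a common point $x$. Suppose that a direction $d$ at $x$ is bad. Moving its base point slightly into $d$ changes no $\delta_e$, and gives a bad direction which, with its base point, misses $x$. This is a contradiction.

Now send $gv$ to $gx$ and map every tree $Y_\sigma$ injectively. Suppose that a level has a closed component. An innermost one encloses a finite nonempty set of vertices. Choose one whose value is farthest from the level, and assume that it is $v$. No $g_e\ne1$ fixes $x$, since otherwise all the vertices $g_e^kv$ would be enclosed. So all the points $g_e^{\pm1}x$ with $g_e\neq1$ lie in one direction at $x$. This direction is bad, a contradiction.

For $\eps>1$ a reduced test has no folds. So a nontrivial one pushes $v$ in some direction $d$, and $\Delta w=\sum\widetilde\omega_e\delta_e(d)\ge0$. If $\Delta w>0$, then $\Delta E>0$ for large $\eps$.

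If $\Delta w=0$, then every $\delta_e(d)$ vanishes by independence. The vertices of each tetrahedron then lie along an arc and are all pushed the same way along it. The differences between the cells of $T$ and of $S$ telescope along this arc, so $\Delta\chi=0$. Hence the sweep is taut for large $\eps$.
\end{proof}

\subsection{Lowering the excess}
Fix $\eps$, and let $f$ be taut with $\ex(f)=k>0$. There is only one neutral test with $\Delta\chi=k$. Indeed, if $U$ and $U'$ are two, then the tests $U_1,U_2,U_3$ of Corollary~\ref{exch} all have $\Delta\chi=k$. By Lemma~\ref{parity} they have the same markers as $U$, so $U'=U$. Denote this test by $U(f)$.

A sweep is \emph{ahead} of $f$ if some marker has moved, and every marker that has moved lies in the direction in which $U(f)$ pushes it.

We will iterate small moves transfinitely. In each case the markers move monotonically along arcs. At a countable limit ordinal, we take a limit along a cofinal sequence, which is taut by Theorem~\ref{glue}. Such a process cannot continue through all countable ordinals, because $Y$ is a countable union of arcs together with ends and some marker advances at every step.

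\begin{lem}[One step]\label{step}
There are taut sweeps $f_n\to f$ which are ahead of $f$ and have excess $k$.
\end{lem}

\begin{proof}
Choose a minimal neutral test $U\subset U(f)$. By Lemma~\ref{parity}, $\Delta\chi(U)\neq0$. Let $f_n$ be given by Theorem~\ref{move}. By Theorem~\ref{glue}, every taut sweep near $f$ has excess at least $k$.

\smallskip
\noindent\emph{Case 1: $U(f)$ does not contain all the markers.}
Then $U=U(f)$ by Lemma~\ref{parity}. A neutral test in $W\setminus U$ has $\Delta\chi\le0$, since its union with $U$ is a neutral test for $f$. By Lemma~\ref{parity}, a nontrivial neutral test in the new slabs pushes all the markers of $U$ forward or all of them backward. So it has $\Delta\chi=\pm k$, by Corollary~\ref{exch}. Hence $\ex(f_n)=k$.

\smallskip
\noindent\emph{Case 2: $U(f)$ contains all the markers.}
For each representative marker, fix an arc starting at its value and leading in the direction in which it is pushed. Consider the taut sweeps whose markers lie on these arcs. They form a metric space, and we fix a small $\eta>0$. By Theorem~\ref{glue}, every such sweep $g$ within $2\eta$ of $f$ has a neutral test with $\Delta\chi=k$ which pushes all the markers forward.

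Suppose that $\ex(g)>k$. Apply Corollary~\ref{exch} to this test and to $U(g)$. One of $U_1,U_2$ is then a forward neutral test with $\Delta\chi>k$. Its marker set is $X$ or $X^c$, which we call the \emph{type} of $g$, and so it is minimal. Each type is an open condition by Theorem~\ref{glue}. The two types exclude each other: by Corollary~\ref{exch}, forward neutral tests with marker sets $X$ and $X^c$ have values of $\Delta\chi$ adding up to $k$.

Assume, for a contradiction, that every such sweep which is ahead of $f$ and within $2\eta$ of $f$ has excess greater than $k$. We may assume that all the $f_n$ have type $X$. Starting from $f_n$, apply Theorem~\ref{move} repeatedly, in small steps, to the forward test with marker set $X$. By openness and exclusivity, the type remains $X$ at both successor and limit stages. So the process reaches a sweep $g_n$ whose distance from $f$ lies between $\eta$ and $2\eta$, and in which the markers of $X^c$ are where they were in $f_n$.

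Let $g$ be a limit of the $g_n$. In $g$, the markers of $X^c$ have the same values as in $f$. Some marker has moved, since $g\neq f$ and only finitely many taut sweeps have the marker values of $f$.

Each slab $W_y(g)$ with $y$ a singular value of $f$ sits inside $W_y(f)$. The regions between $S_d(f)$ and $S_d(g)$ form a test $U''$ for $f$, whose markers are those that have moved. These regions are swept by slabs of $g$ with two sides, and by tautness the two sides of each have equal energy. So $U''$ is neutral, and its marker set is $X$. By Theorem~\ref{glue} and Corollary~\ref{exch}, $U''$ induces the forward test of $g_n$ with marker set $X$. Thus $\Delta\chi(U'')>k$, contradicting $\ex(f)=k$. Since $\eta$ was arbitrarily small, the lemma follows.
\end{proof}

\begin{lem}[No escape to an end]\label{end}
Suppose that $G$ fixes an end $\xi$, and let $f$ be nontrivial and taut. Then no marker has value $\xi$. A neutral test that pushes all the markers toward $\xi$ has $\Delta\chi=0$.
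\end{lem}

\begin{proof}
If $W_\xi$ were nonempty, its frontier would be a single level, covering a nonempty closed normal surface without spheres. Then $W_\xi$ itself would be a test with $\Delta E<0$.

For $y\ne\xi$, let $d(y)$ be the direction at $y$ toward $\xi$. In each cell, the sum over $y$ of
\[
\sum_{d\neq d(y)}E(S_d)-E(S_{d(y)})
\]
vanishes. Indeed, subdivide the tree of the cell into arcs that map monotonically toward $\xi$; each arc contributes once with each sign. The same holds for $\chi$.

Let $U$ be a neutral test pushing all the markers toward $\xi$. The complement of $U_{d(y)}$ in $W_y$ has no markers, so $T_{d(y)}$ is parallel to a union of components of the other levels at $y$. The remaining components of those levels cover a closed normal surface $F$ without spheres. The identity above gives $\Delta E(U)+E(F)=0$, so $F$ is empty. The identity for $\chi$ then gives $\Delta\chi(U)=0$.
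\end{proof}

\begin{proof}[Proof of Theorem~\ref{exist}]
By Lemmas~\ref{cont} and~\ref{start}, it suffices to replace a nontrivial taut sweep $f_0$ of excess $k>0$ by one of smaller excess.

Iterate Lemma~\ref{step} transfinitely, for as long as the excess remains $k$. Whenever taut sweeps $g_n\to g$ all have excess $k$, including $g$, Theorem~\ref{glue} shows that $U(g)$ induces $U(g_n)$. We use this at successor stages, where we take the step sufficiently small, and at limit stages. It shows that the set of pushed markers never changes, and that no marker is ever pushed back along the arc it has traveled. It also shows that a marker which has not yet moved is still pushed in its original direction. So the markers move monotonically, and all the sweeps are ahead of $f_0$.

The process must stop, and it can only do so at a limit stage. The sweep $f$ obtained there is taut and has excess different from $k$. By Theorem~\ref{glue}, its excess is less than $k$.

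Suppose that $f$ is trivial. Then all its markers lie at a fixed end $\xi$. No marker of $f_0$ lies at $\xi$, so $U(f_0)$ pushes all the markers toward $\xi$. Lemma~\ref{end} gives $k=0$, a contradiction.
\end{proof}

\section{The Essential Lamination}\label{lamination}

\subsection{Light disks in the universal cover}
Let $f$ be a taut sweep of $\wM$. We first remove the hypothesis in Lemma~\ref{light} that the disk is disjoint from its translates.

\begin{lem}[Finite covers]\label{cover}
If $G'\le G$ is a normal subgroup of finite index, then $f$ is taut as a $G'$-equivariant sweep.
\end{lem}

\begin{proof}
It suffices to find an optimal $G'$-invariant test which is $G$-invariant. We use the PL minimal surfaces of Jaco and Rubinstein \cite{JR1}.

All optimal $G'$-invariant tests agree with a fixed collar outside a $G$-invariant cocompact union of blocks. Measure the length of their normal arcs inside this union, regarding each block as lying in its own ideal tetrahedron. Among all optimal tests, choose $U$ of least length. This is possible since there are finitely many of them and none has a vertex-linking component. Let $U'$ be another such minimizer, for instance a translate of $U$.

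We show that $T$ and $T'$ do not cross. By the Meeks--Yau trick, as in \cite{JR1}, it suffices to consider transverse intersections and to show that they lead to a saving of length by exchange and round-off. We may assume that no circle of intersection lies inside a tetrahedron.

Suppose that a circle of intersection bounds a light disk in $T$ or $T'$. Take such a disk of least weight, and then of least length; say it lies in $T'$. By Lemma~\ref{light}, its boundary bounds a disk of no greater weight in $T$. Exchanging the disks and rounding the corner gives a shorter optimal test. So there is no such circle.

Cut and paste now produces two tests, with parts
\[
U_d\cap U'_d
\qquad\text{and}\qquad
(U_d\cup U'_d)\setminus\bigcup_{d'\ne d}(U_{d'}\cup U'_{d'}).
\]
They have no light spheres, and together they use every piece of $T$ and $T'$ once. So both are optimal. If $T$ and $T'$ crossed, rounding the corners would make one of them shorter than $U$.

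Hence the surfaces do not cross, and the first of these two tests is again a minimizer. Applying this to the finitely many translates of $U$ gives a $G$-invariant optimal test.
\end{proof}

By residual finiteness, any disk in a slab is disjoint from its translates under some such $G'$. So the conclusion of Lemma~\ref{light} holds for every light disk properly embedded in a slab. The next lemma allows the disk to cross other levels.

\begin{lem}[Least weight disks]\label{least}
Let $D\subset\wM$ be an embedded light disk, transverse to a level $S_d$, with $\partial D\subset S_d$. Then $\partial D$ bounds a disk in $S_d$ of weight at most $w(D)$.
\end{lem}

\begin{proof}
Take a finite subcomplex containing the $3L$-neighborhood of $D$. Its values form a finite subtree. Draw the slab bounded by $S_d$, and the slabs at the singular values and branch points of this subtree. Within the subcomplex, each region between the drawn levels is part of a slab or is a product, and a product region is normally isotopic to part of a slab. Make $D$ transverse to the drawn levels.

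Every subdisk of $D$ bounded by a circle of intersection contains an innermost one. The boundary of the innermost subdisk bounds a disk of no greater weight in a level. Among the disks in drawn levels that are bounded by circles of intersection, including $\partial D$, let $D_0$ have least weight, and choose it innermost. Then every subdisk of $D$ bounded by a circle of intersection has weight at least $w(D_0)$.

If $\partial D_0=\partial D$, we are done. Otherwise, replace the subdisk of $D$ bounded by $\partial D_0$ with a push-off of $D_0$. This reduces the number of circles and does not increase the weight. All the remaining circles lie on the original disk, so the process stays in the chosen subcomplex. The lemma follows by induction.
\end{proof}

\subsection{Passing to the limit}
The last step is a combinatorial version of Gabai's limits of least area disks \cite{Ga}; compare \cite{Br}.

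\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{exist}, there is a nontrivial taut sweep with $\eps=1/n$. Let $\Sigma_n$ be a component of one of its levels. It is a noncompact normal surface that crosses none of its translates.

Let $B\subset\wM$ be a ball in general position with $w(\partial B)\le n$. By Lemma~\ref{least}, each circle of $\Sigma_n\cap\partial B$ bounds a disk in $\Sigma_n$ of weight at most $w(\partial B)$. Since $\Sigma_n$ is not closed, we obtain:
\begin{itemize}
\item[$(*)$] each component of $\Sigma_n\cap B$ lies in a disk of $\Sigma_n$ of weight at most $w(\partial B)$.
\end{itemize}

The connected immersed normal surfaces in $\wM$ with a chosen normal disk, taken up to the action of $G$, form a compact space under pointed convergence. Pass to a subsequence so that the closures of the sets of pointed copies of $\Sigma_n$ converge in the Hausdorff topology. The surfaces in the limit are noncompact and do not cross one another.

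Two of their sheets through a given edge are parallel until they first diverge, and the way they diverge orders them along the edge. So the sheets through an edge form a compact metrizable ordered set. Embed this set in the edge, equivariantly, and extend over the faces and tetrahedra. This gives a nonempty normal lamination $\Lambda$ of $M$. Every compact part of a lifted leaf is a copy of part of a translate of $\Sigma_n$ for all large $n$.

We verify the conditions in the definition of an essential lamination \cite{GO}. Every compact subset of $\wM$ lies in a ball. So $(*)$ shows that the lifted leaves are simply connected, and hence are planes. Therefore no leaf is a sphere or a torus bounding a solid torus, and the complementary regions have incompressible boundary. By $(*)$, no lifted leaf lies in a ball. Since $M$ is irreducible, the complementary regions are irreducible.

It remains to exclude end-compressions. Suppose that there is one. Isotope it so that its end is a vertical strip between parallel normal disks, and lift it to $\wM$. Cut it off along a fiber far out in the strip. This gives a disk $R$, bounded by that fiber and by an arc $\alpha$ in a leaf. We may keep the strip disjoint from $\beta$, so $w(R)$ does not depend on where we cut.

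Let $R\times I$ be a neighborhood of $R$, widened along the strip so as to contain $k$ of the edge segments adjacent to the strip. We can make $k$ as large as we like by cutting far enough out. The disk $\alpha\times I$ in the leaf has weight at least $2k$. The rest of $\partial(R\times I)$ is a disk with the same boundary and with weight $2w(R)$. For $k>w(R)$ and large $n$, this contradicts Lemma~\ref{least} for a translate of $\Sigma_n$. Hence $\Lambda$ is essential.
\end{proof}

\end{document}
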